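\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}\newcommand{\bP}{\mathbf P}\newcommand{\bE}{\mathbf E}
\newcommand{\ve}{\varepsilon}\newcommand{\Ga}{\Gamma}\newcommand{\la}{\lambda}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Selection in the multicomponent Becker-D\"oring model]{Selection of the Lifshitz-Slyozov-Wagner profile in the multicomponent Becker-D\"oring model}
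\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Becker-D\"oring equations for an ideal mixture of any number of components, with diffusion limited rates and arbitrary transport coefficients. When these coefficients differ, the growth of a cluster depends on its fluctuating composition, and the size distribution obeys no closed equation.

The main result describes every supercritical solution whose initial data decay like $\exp(-\ell^p)$ in the cluster size $\ell$, with $p>2/3$. The excess mass goes into clusters of one common composition, whose size grows linearly in time. Their rescaled distribution converges to the smooth self-similar profile of Lifshitz, Slyozov and Wagner (LSW). The coarsening rate is a weighted harmonic mean of the rates of the pure components.

The proof follows individual clusters. A large deviation estimate and a coupling show that attachment noise makes the far tail of the distribution locally exponential. Every scaling limit is then an LSW solution on $0<t<\infty$ with a one-sided distortion bound. A maximum principle at the edge of the support shows that only one such solution has the given mass.
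\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model and its selection principle}
Our subject is the Becker-D\"oring (BD) model \cite{BD} for clusters built from $k\ge1$ kinds of molecules. A cluster is a vector $X\in\mathbb N_0^k$ of size $\ell=|X|=\sum_iX_i$. Its density evolves by
\begin{gather}
\dot c_X=\sum_{i=1}^k\big(J_{i,X-e_i}-J_{i,X}\big),\qquad |X|\ge2,\label{BD1}\\
J_{i,X}=J^+_{i,X}-J^-_{i,X}=d_i\,z_i\,\ell^{1/3}c_X-d_i\,\frac{X_i+1}{\ell+1}\,b_{\ell+1}\,c_{X+e_i},\qquad b_\ell=\ell^{1/3}+q .\label{BD2}
\end{gather}
Here $e_i$ are the unit vectors, terms with a negative index vanish, and $d_i,q>0$. The monomer activities $z_i(t)$ act as a boundary condition and are fixed by the conservation laws:
\begin{equation}\label{BD3}
c_{e_i}=z_i,\qquad s_iz_i+\sum_{|X|\ge2}X_ic_X=\rho_i,\qquad i=1,\dots,k .
\end{equation}
The constant $s_i>0$ is the solubility of component $i$, and $d_i$ is its transport coefficient. The evaporation rate in \eqref{BD2} combines the laws of Raoult and Kelvin. For $k=1$ and $s_1=1$ this is the classical BD model of diffusion limited growth in three dimensions.

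We write $\theta=\sum_iz_i-1$ for the supersaturation. The equilibria are
\[
\pi^z_X=\frac{\ell!}{X_1!\cdots X_k!}\,z^XQ_\ell,\qquad Q_\ell=\prod_{j<\ell}\frac{j^{1/3}}{b_{j+1}}=\exp\Big(-\big(\tfrac32q+o(1)\big)\ell^{2/3}\Big),
\]
and they have finite mass when $\theta\le0$. Put $\rho_s=\sum_{\ell\ge2}\ell Q_\ell$. The masses $\rho_i>0$ are \emph{supercritical} if $\sum_i\rho_i/(s_i+\rho_s)>1$. In that case we define the excess mass $M>0$, the composition $\omega$ and the effective coefficient $\bar d$ by
\begin{equation}\label{omega}
\omega_i=\frac{\rho_i}{s_i+\rho_s+M},\qquad \sum_i\omega_i=1,\qquad \frac1{\bar d}=\sum_i\frac{\omega_i}{d_i}.
\end{equation}
With $\pi=\pi^\omega$ and $\Psi(r)=r\log r-r+1$, the free energy and its dissipation are
\[
\cF=\sum_is_i\omega_i\Psi\Big(\frac{z_i}{\omega_i}\Big)+\sum_{|X|\ge2}\pi_X\Psi\Big(\frac{c_X}{\pi_X}\Big),\qquad \cD=\sum_{i,X}J_{i,X}\log\frac{J^+_{i,X}}{J^-_{i,X}} .
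\]
By a solution we mean a continuous non-negative solution of \eqref{BD1}--\eqref{BD3} with $\cF(t')+\int_t^{t'}\cD\le\cF(t)$ for $t<t'$. For the data considered below, the truncation method of \cite{BCP} produces one; see \cite{S1} for $k=2$.

\medskip

For $k=1$, Ball, Carr and Penrose \cite{BCP} showed that the excess mass escapes to infinite size. Conlon and Schlichting \cite{CS} proved the same for a non-local Fokker-Planck analogue, and Scholten \cite{S2} recently proved it for $k=2$. These results leave open how the mass escapes. Penrose \cite{P} and Vel\'azquez \cite{V1} argued that it follows the LSW equation \cite{LS,W}. Niethammer \cite{N} and Schlichting \cite{Sch} justified this limit on finite rescaled time intervals.

The LSW equation has a whole family of self-similar solutions, and its solutions need not approach any of them \cite{NP}. Stability results for it are in \cite{NV,CN,CD1}. The \emph{selection principle} \cite{V1,Me} asserts that the noise in the BD model picks out the smooth one. Conlon and Dabkowski \cite{CD2}, following \cite{CDW}, proved such a principle for the diffusive Carr-Penrose model, which has a linear drift and no nucleation. For mixtures, formal arguments \cite{SS,KPS,KV,K} predict the same profile with a modified rate. We prove this prediction for \eqref{BD1}--\eqref{BD3}.

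\begin{assumption}\label{ass}\
\begin{enumerate}
\item[(a)] The masses $\rho_1,\dots,\rho_k$ are positive and supercritical.
\item[(b)] $\sum_X\exp(|X|^p)\,c_X(0)<\infty$ for some $p\in(2/3,1)$.
\end{enumerate}
\end{assumption}

The tail function of the smooth LSW profile is
\begin{equation}\label{W}
W(w)=\exp\Big(-\int_0^w\frac{dv}{2-3v^{1/3}+v}\Big),\qquad 0\le w<1 .
\end{equation}

\begin{theorem}\label{main}
Suppose Assumption~\ref{ass} holds, and let $\Lambda(t)=\frac12\bar d\,q\,t$. Then for every bounded continuous $\varphi:[0,\infty)^k\to\mathbb R$ with $\varphi(0)=0$,
\[
\lim_{t\to\infty}\sum_X|X|\,c_X(t)\,\varphi\Big(\frac X{\Lambda(t)}\Big)=\frac M{\int_0^1W}\int_0^1\varphi(w\omega)\,w\,\big(-W'(w)\big)\,dw .
\]
Moreover $z(t)\to\omega$, and $\int_0^t\theta(s)\,ds\sim\frac32q\int_0^t\Lambda(s)^{-1/3}ds$.
\end{theorem}

\begin{remark}
The pure component $i$ coarsens at the rate $\frac12d_iq$. By \eqref{omega}, $\Lambda'$ is the harmonic mean of these rates with weights $\omega_i$. This is the mixing rule proposed in \cite{KPS}. No smallness or preparation of the data is required, so pure monomer data are included. We obtain no rate of convergence, and we do not treat non-ideal mixtures or other growth exponents.
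\end{remark}

\subsection{Relation with the one-dimensional theory}
If the $d_i$ are not all equal, the size of a cluster is not a Markov process. One-dimensional tools, such as maximum principles for tail sums or the propagation of log-concavity in \cite{CDW,CD2}, are then unavailable. We proceed as follows.

In \S\ref{s2} we find the coarsening scale up to factors $t^{o(1)}$. The first step compares the dissipation with the time that mass needs to escape, as in \cite{S2}. In \S\ref{s3} we show that large clusters nearly follow LSW characteristics, and in \S\ref{s4} that the errors stay small for all time.

The selection takes place in \S\ref{s5}. The clusters that survive until time $e^\xi$ are singled out by fluctuations around the much earlier time $\xi^{3/2}$. At that time the tail is log-concave up to a large error. Since the exponential moments of the number of attachments are exactly log-convex, this crude information forces the tail to be locally exponential. In \S\ref{s6} we classify the resulting scaling limits.

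The Schwarzian derivative and quadratic approximations of the characteristics were brought into the LSW problem in \cite{NV,V2,CN}. The distortion and cross-ratio inequalities below come from one-dimensional dynamics \cite{dMvS}.

\subsection{Reduction to the motion of one cluster}
We rescale time so that $\bar d\,q=1$, and put $\zeta=z-\omega$. Constants $c,C>0$ may depend on the coefficients and the data. Constants $C$ in exponents depend only on $k$. Small parameters are always fixed before time tends to infinity.

Given the bounded function $z(\cdot)$, equation \eqref{BD1} is the forward equation of a Markov chain with generator $\cL$. It jumps from $X$ to $X+e_i$ at rate $d_iz_i\ell^{1/3}$ and to $X-e_i$ at rate $d_iX_ib_\ell/\ell$. It is killed at $\ell=1$, and dimers are born at a bounded rate. Thus $c_X(t)=\bP(X(t)=X)$ for a measure $\bP$ on paths, and the paths born before time $t$ have measure at most $C(1+t)$.

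We use Freedman's inequality \cite{DZ} throughout. If a martingale $\cM$ starts at $0$ and has jumps at most $j$, then
\begin{equation}\label{Fr}
P\big(\sup\cM\ge g,\ \langle\cM\rangle\le v\big)\le\exp\big(-g^2/(2v+2jg)\big).
\end{equation}

The right measure of size is $x=\bar d\sum_iX_i/d_i$. It is comparable to $\ell$, equals $\ell$ when $X$ is parallel to $\omega$, and satisfies
\begin{equation}\label{Lx}
\cL x=q^{-1}\theta\,\ell^{1/3}-1 .
\end{equation}
We set $u=x^{2/3}$, $\chi=X/x-\omega$ and $\Theta(t)=\frac2{3q}\int_0^t\theta$. A \emph{characteristic} is a solution of
\begin{equation}\label{char}
\Ga'=\Theta'-\tfrac23\Ga^{-1/2},
\end{equation}
extended by $0$ after extinction. Let $\Phi_{s,t}$ be the flow map, defined on the values that survive until $t$. Two solutions $u,u'$ separate at the exponential rate
\[
\mu(u,u')=\tfrac23\,\frac{u^{-1/2}-u'^{-1/2}}{u'-u}>0,
\]
which decreases in both arguments.

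The function $V(u)=-\frac23u^{-1/2}$ has $V'>0$, $V''<0$ and $V'''>0$. So $\Phi=\Phi_{s,t}$ is concave with $\Phi'\ge1$. Its Schwarzian derivative $\int V'''(\Ga)(\Phi'_{s,\tau})^2d\tau$ is positive, which means that $(\Phi')^{-1/2}$ is concave. Hence for $v_0<v<v'$ in the domain,
\begin{equation}\label{Koebe}
1\le\frac{\Phi'(v)}{\Phi'(v')}\le\Big(\frac{v'-v_0}{v-v_0}\Big)^2 .
\end{equation}
If four ordered solutions have successive gaps $a,b,c$, then
\begin{equation}\label{cross}
(1+b/a)(1+b/c)\quad\text{is non-increasing in time,}
\end{equation}
because its logarithmic derivative is $-b(a+b+c)$ times a third divided difference of $V$. These facts hold for any forcing in place of $\Theta$, and the solution is a concave function of the forcing.

\section{The coarsening scale}\label{s2}

\subsection{Strategy and results}

\begin{proposition}\label{apriori}
As $t\to\infty$,
\begin{equation}\label{ap1}
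\cF(t)\le t^{-1/3+o(1)},\qquad|\zeta(t)|\le t^{-1/6+o(1)},\qquad\int_t^{2t}|\zeta|^2\le t^{1/3+o(1)} .
\end{equation}
For each $\delta\in(0,1/3)$,
\begin{equation}\label{ap2}
\sum_{\ell\ge t^\delta}c_X(t)\le t^{-1+o(1)},\qquad\sum_{\ell\ge t^{1-\delta}}\ell\,c_X(t)\to M .
\end{equation}
\end{proposition}

The proof uses three lemmas. The first bounds the largest clusters.

\begin{lemma}\label{size}
If $K^{2/3}\ge C(1+\int_0^t\theta_+)$, then
\[
\bP\big(\sup\nolimits_{s\le t}\ell(s)>K\big)\le C(1+t)\exp\big(-c\min\{K^p,K^{5/3}/t\}\big).
\]
\end{lemma}
\begin{proof}
Clusters of initial size above $cK$ have measure at most $Ce^{-cK^p}$. Any other cluster must increase $x$ by a fixed multiple of $K$. By \eqref{Lx} the drift supplies at most half of this. The martingale part has bounded jumps and quadratic variation at most $CK^{1/3}t$, so \eqref{Fr} applies.
\end{proof}

Once Proposition~\ref{apriori} is proved, it follows that sizes above $t^{1+\delta}$ are negligible. The number of clusters with $\ell\ge t^{1-\delta}$ is then $t^{-1+o(1)}$.

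The second lemma concerns a fixed time. Define the force $f$ by
\[
f_i(X)=z_i-(1+q\ell^{-1/3})X_i/\ell,\qquad\text{so that}\quad\cL X_i=d_i\ell^{1/3}f_i,\quad\sum_if_i=\theta-q\ell^{-1/3}.
\]

\begin{lemma}\label{static}
For $L\ge8$,
\begin{equation}\label{shell}
\sum_{L\le\ell<2L}|f|^2c_X\le CL^{-1/3}\cD+CL^{-1}\sum_{L/2\le\ell\le4L}c_X .
\end{equation}
Let $2\le R\le K$, $E=\sum_{\ell>R}\ell^{2/3}c_X$ and $E'=E+\sum_{\ell>K}\ell c_X$. Then
\begin{gather}
|\zeta|\le C(K^{1/3}+R^2)\sqrt{\cD}+CE',\label{st1}\\
c|\zeta|^2+cE-Ce^{-cR^{2/3}}\le\cF\le C\big(K^{2/3}\cD+R^C\cD^{1/3}+E'+e^{-cR^{2/3}}\big).\label{st2}
\end{gather}
\end{lemma}

The third lemma says that clusters cannot rest at the critical size. Put $E_L=\sum_{L\le\ell<2L}\ell^{2/3}c_X$, and let $\hat E_L$ be the same sum over $L/C\le\ell\le CL$.

\begin{lemma}\label{unstable}
For $L\ge C$ and $\tau=CL\log L$,
\[
E_L(t)\le C\log L\int_t^{t+\tau}\big(\cD+L^{-4/3}\hat E_L\big)\,ds .
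\]
\end{lemma}

\subsection{Proof of Lemmas~\ref{static} and~\ref{unstable}}

\begin{proof}[Proof of Lemma~\ref{static}]
We use $\cD\ge\sum J^2/(J^++J^-)$, which also gives $\sum|J|\le C\sqrt\cD$.

\emph{Large clusters.} Let $0\le\phi_\ell\le1$ equal $1$ on $[L,2L]$, vanish outside $[L/2,3L]$, and have increments $O(1/L)$. Put $G=\sum\phi_\ell\ell^{1/3}|f|^2c_X$ and $G'=L^{-2/3}\sum_{L/2\le\ell\le4L}c_X$. Since $f$ is bounded with increments $O(1/\ell)$, summation by parts gives
\[
\sum_{i,X}J_{i,X}\,\phi_\ell f_i(X)/d_i=G+O(G').
\]
By Cauchy-Schwarz the left side is at most $C(\cD(G+G'))^{1/2}$. This proves \eqref{shell}. Summing over dyadic $L\in[4R,K]$, and using that the mass is bounded, we get
\begin{equation}\label{force}
\sum_{\ell>4R}\ell|f|c_X\le C(K^{1/3}\sqrt\cD+E'),\qquad\sum_{\ell>4R}\ell|f|^2c_X\le C(K^{2/3}\cD+E').
\end{equation}

\emph{Small clusters.} Let $\ell_*\in[0,\infty]$ be the largest integer with $\theta\ell_*^{1/3}\le q$. For $|X|=\ell+1$,
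\[
b_{\ell+1}c_X=\ell^{1/3}\sum_iz_ic_{X-e_i}-\sum_iJ_{i,X-e_i}/d_i ,
\]
and $\pi^z$ satisfies the same relation with $J=0$. Let $n_\ell$, $\delta_\ell$ and $j_\ell$ be the sums over $|X|=\ell$ of $c_X$, $|c_X-\pi_X^z|$ and $\sum_i|J_{i,X}|/d_i$. Then
\[
b_{\ell+1}\delta_{\ell+1}\le b_\ell\delta_\ell+j_\ell\quad(\ell\le\ell_*),\qquad b_{\ell+1}n_{\ell+1}\ge b_\ell n_\ell-j_\ell\quad(\ell>\ell_*).
\]
Since $\delta_1=0$ and $b_\ell n_\ell\to0$, we have $\delta_\ell\le C\sqrt\cD$ for $\ell\le\ell_*+1$ and $n_\ell\le C\sqrt\cD$ for $\ell>\ell_*$. So $\tilde\pi=\pi^z1_{\ell\le\ell_*}$ satisfies
\begin{equation}\label{small}
\sum_{|X|=\ell}|c_X-\tilde\pi_X|\le C\sqrt\cD,\qquad\sum_{|X|=\ell}\tilde\pi_X\le e^{q\ell^{2/3}}Q_\ell\le Ce^{-c\ell^{2/3}}.
\end{equation}
If $\theta>0$, both bounds apply at $\ell_*+1$ and give $Q_{\ell_*+1}\le C\sqrt\cD$. Hence $\theta_+\to0$ as $\cD\to0$.

\emph{Monomers.} Let $\eta$ be the right side of \eqref{st1}, which we may assume to be small. Put $M'=\sum_{\ell>4R}\ell c_X$ and $\tilde\rho=\sum\ell(1+\theta)^{\ell-1}Q_\ell$, summed over $2\le\ell\le\min(\ell_*,4R)$. By \eqref{BD3}, \eqref{force} and \eqref{small},
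\[
z_i(s_i+\tilde\rho+M')=\rho_i+O(\eta),\qquad\theta M'=O(\eta).
\]
As $\eta\to0$ we have $\sum z_i\le1+o(1)$, and $\tilde\rho\le\rho_s+o(1)$ by dominated convergence. Comparison with \eqref{omega} gives $M'\ge M/2$. Hence $\theta=O(\eta)$. It follows that $\tilde\rho+M'=\rho_s+M+O(\eta)$, and this gives \eqref{st1}.

\emph{Free energy.} The lower bound in \eqref{st2} follows from $\pi\Psi(c/\pi)\ge cw-\pi e^w$ with $w=-\frac12\log Q_\ell$. For the upper bound we may assume $\cD\le1$. Stirling's formula gives $-\log\pi_X\le C\ell|X/\ell-\omega|^2+C\ell^{2/3}$, and $c_X$ is bounded. By \eqref{force}, the sizes $\ell>4R$ therefore contribute at most $C(K^{2/3}\cD+E'+|\zeta|^2+e^{-cR^{2/3}})$.

For $\ell\le4R$, replacing $c_X$ by $\tilde\pi_X$ costs at most $CR^C\cD^{1/3}$, because $r\log r$ is locally H\"older of order $2/3$. Finally $\sum\pi\Psi(\tilde\pi/\pi)\le C|\zeta|^2$. This follows from $\pi^z_X/\pi_X=\prod(z_i/\omega_i)^{X_i}$, the decay in \eqref{small}, and $\sum_{\ell>\ell_*}Q_\ell\le C\theta^2$. Now apply \eqref{st1}.
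\end{proof}

\begin{proof}[Proof of Lemma~\ref{unstable}]
Start two independent clusters $X,X'$ at time $t$ from one state with $L\le\ell<2L$. Stop them at $t+\tau$ or when either size leaves $[L/C,CL]$. Let $\Delta=x-x'$, $\bar f=|f(X)|+|f(X')|$ and $\cA=\int L^{1/3}\bar f^2ds$.

From $X/\ell=(z-f)/(1+q\ell^{-1/3})$ we get $\ell-\ell'=\alpha\Delta+O(L\bar f)$ with $c\le\alpha\le C$. Also $\theta=q\ell^{-1/3}+O(\bar f)$. The quadratic variation of $\Delta$ grows at a rate $v\asymp L^{1/3}$. Take $\phi=\frac12\log(\Delta^2+\sigma^2)$ with $\sigma=AL^{2/3}$ and $A\ge1$. By \eqref{Lx},
\[
\cL\phi\ge\frac cL\,\frac{\Delta^2}{\Delta^2+\sigma^2}+\frac v2\,\frac{\sigma^2-\Delta^2}{(\Delta^2+\sigma^2)^2}-C\big(L^{-2/3}\bar f+L^{-1/3}\bar f^2+L^{-5/3}\big).
\]
For a large fixed $A$ the first two terms add up to at least $c'/L$. So $\cL\phi\ge c/L-CL^{-1/3}\bar f^2$.

The function $\phi$ can increase by at most $\log L$. If the pair runs until $t+\tau$ with probability at least $1/2$, then $\cA$ has mean at least $L^{2/3}$. Otherwise one cluster moves a distance $cL$ with probability at least $1/2$. Its martingale part is of order $(L^{1/3}\tau)^{1/2}=o(L)$, and its drift is at most $C(L^{1/3}\tau\cA)^{1/2}$. In either case $\cA$ has mean at least $cL^{2/3}/\log L$. Sum over the starting states with weights $c_X(t)$ and use \eqref{shell}.
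\end{proof}

\subsection{Proof of Proposition~\ref{apriori}}
Let $\delta$ be small, $R=t^\delta$ and $K^{2/3}=t^{2/3}+C\int_0^{4t}\theta_+$. By Lemma~\ref{size}, $E'-E=O(t^{-10})$ on $[t,2t]$. For $R\le L\le t^{1-\delta}$ and $t'\le3t$, Lemma~\ref{unstable} gives
\[
\int_t^{t'}E_L\le C\log^2t\,\Big(L\cF(t)+L^{-1/3}\int_t^{t'+\tau}\hat E_L\Big).
\]
Iterating this a fixed number of times yields
\begin{equation}\label{EL}
\int_t^{2t}E_L\le CL\,\cF(t)\log^2t+t^{-10}.
\end{equation}
Sizes above $t^{1-\delta}$ contribute at most $Ct^{-(1-\delta)/3}$ to $E$. Averaging \eqref{st2} over $[t,2t]$, we find
\[
\cF(2t)\le C\,\frac{K^{2/3}}t\big(\cF(t)-\cF(2t)\big)+o(1)\cF(t)+Ct^{-1/3+C\delta}.
\]
Since $K^{2/3}\le Ct$, this shows $\cF\to0$. Then $\theta\to0$ and $K^{2/3}=o(t)$, and the same inequality gives $\cF\le Ct^{-1/3+C\delta}$. This proves the first two bounds in \eqref{ap1}.

Suppose $K^{2/3}\le t^{\alpha+o(1)}$ with $\alpha\ge2/3$. By \eqref{st1}, $\int_t^{2t}|\zeta|^2\le t^{\alpha-1/3+o(1)}$. By Cauchy-Schwarz, $\alpha$ may then be replaced by $1/3+\alpha/2$. Iterating from $\alpha=1$ gives the third bound.

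By Pinsker's inequality the mass in sizes $\ell\le R$ differs from its value for $\pi$ by at most $CR\sqrt\cF$. The sizes $R<\ell<t^{1-\delta}$ carry mass at most $t^{(1-\delta)/3}E\to0$. This gives the second part of \eqref{ap2}.

By \eqref{EL}, with $\delta$ arbitrarily small, the first part holds on average over $[t/2,t]$. To pass to time $t$, note that $\cL x\le-1/2$ for $\ell\le R$. Hence $\exp(cR^{-1/3}x)$ is a supermartingale there. The clusters that rise from $R/C$ to $R$ during $[t/2,t]$ therefore have measure at most $Cte^{-cR^{2/3}}$. \qed

\section{The paths of large clusters}\label{s3}

\subsection{Notion of regular paths and results}
Let $\nu>0$ be small, $0<\ve\le\nu^2$ and $m(t)=t^{2/3-\ve}$. A cluster is \emph{large} at time $t$ if $u(t)\ge m(t)$. Its failure to solve \eqref{char} is measured by the defect
\[
\cE(t)=u(t)-\Theta(t)+\tfrac23\int^tu^{-1/2}ds .
\]

\begin{definition}
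A path is \emph{$n$-regular} on $[t_0,t_1]$ if for all $t$ in this interval
\begin{equation}\label{range}
\tfrac12m(t)\le u(t)\le t^{2/3+\ve},\qquad|\chi(t)|\le t^{-1/7},
\end{equation}
and the oscillation of $\cE$ on $[t,2t]\cap[t_0,t_1]$ is at most $\sqrt n\,t^{1/3+C\ve}$.

A \emph{push} of size $a$ at time $t$ multiplies the attachment rates during $[t,t+t^{1-\nu}]$ by $e^\la$, where $\la=\frac32qa\,t^{\nu-1}$. The function $z(\cdot)$ and the births are left unchanged.
\end{definition}

A push of size $a$ raises $u$ by about $a$.

\begin{proposition}\label{regular}
Let $t_0$ be large and $1\le n\le t_0^{2/3-3\nu}$. Outside a set of measure $\exp(-n-t_0^\ve)$, every cluster that is large at some time $t_1\ge t_0$ is $n$-regular on $[t_0,t_1]$. This remains true with pushes of size $|a|\le\sqrt n\,t^{1/3}$ at times $t\ge t_0$ whose successive ratios are at least $2$.
\end{proposition}

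The sign of $\theta$ is not known. The following bound replaces it.

\begin{lemma}\label{Theta}
Let $m=m(t)$. Uniformly for $t/4\le t_1\le t_2\le4t$,
\[
-o(m)\le\Theta(t_2)-\Theta(t_1)\le\frac{t_2-t_1}{10\sqrt m}+o(m).
\]
\end{lemma}

\subsection{Relaxation of the composition}
For $Z\in\mathbb R^k$ let $Y=Z-x(Z)\omega$ and $\cV(Z)=\sum_iY_i^2/(d_i\omega_i)$. Note that $\sum_iY_i/d_i=0$. The vector field $B_i(Z)=d_i(\omega_i\sum_jZ_j-Z_i)$ preserves $x$, and
\begin{equation}\label{Lyap}
B\cdot\nabla\cV=-2\Big(\sum_iY_i^2/\omega_i-\big(\sum\nolimits_iY_i\big)^2\Big)\le-c\cV .
\end{equation}
Indeed the form in brackets is non-negative and vanishes only when $Y$ is parallel to $\omega$.

\begin{lemma}\label{comp}
Let $\kappa>0$ be small and $T$ large. Start a cluster at time $s$, and stop it when $t$ or $\ell$ leaves $[T^{1-\kappa},T^{1+\kappa}]$. Its rates may be multiplied by predictable factors $1+O(T^{-1/3+\kappa})$. Put $s'=s+T^{1-2\kappa}$. With probability at least $1-\exp(-T^{2/3+\kappa})$,
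\begin{equation}\label{chi}
\int_s|\chi|^2\le T^{2/3+C\kappa},\qquad\sup_{t\ge s'}|\chi|^2\le T^{-1/3+C\kappa},\qquad\int_{s'}|\chi|^2\le T^{1/3+C\kappa}.
\end{equation}
For the original rates and $1\le n\le T^{2/3}$, with probability at least $1-3e^{-n}$,
\begin{equation}\label{osc}
\osc_{t\ge s}\cE\le T^{1/2+C\kappa}+\sqrt n\,T^{1/3+C\kappa},\qquad\osc_{t\ge s'}\cE\le\sqrt n\,T^{1/3+C\kappa}.
\end{equation}
A push of size $a$ with $|\la|\le T^{-1/3+\kappa}$ adds $O(|a|)$ to these two bounds.
\end{lemma}
\begin{proof}
The function $H=\cV/x\asymp\ell|\chi|^2$ has gradient $O(|\chi|)$ and Hessian $O(1/\ell)$. The drift of $X$ is $\ell^{-2/3}B(X)+O(\ell^{1/3}\eta)$, where $\eta=|\zeta|+T^{-1/3+\kappa}$. By \eqref{Lyap}, for small fixed $\la_0$,
\[
\exp\Big(\la_0\Big(H+c\int\ell^{1/3}|\chi|^2-C\int\ell^{1/3}\eta^2\Big)\Big)
\]
is a supermartingale. By \eqref{ap1}, with the required probability,
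\[
H(t)+c\int_s^t\ell^{1/3}|\chi|^2\le H(s)+T^{2/3+C\kappa}\quad\text{for all }t .
\]
Since $H(s)\le CT^{1+\kappa}$, the first bound in \eqref{chi} follows. It shows that $H$ drops below $T^{2/3+C\kappa}$ before time $s'$. Restarting at that stopping time gives the other two.

By \eqref{Lx}, $\cE$ has drift $O(|\theta||\chi|+1/\ell)$, which we bound by \eqref{ap1}, \eqref{chi} and Cauchy-Schwarz. Its martingale part has jumps at most $T^{-1/3+\kappa}$ and quadratic variation at most $T^{2/3+C\kappa}$. Now use \eqref{Fr}.
\end{proof}

\subsection{Proof of Lemma~\ref{Theta} and Proposition~\ref{regular}}
We apply Lemma~\ref{comp} with $T=t$ and $\kappa=2\ve$, starting at $t/4$ and at each jump time in $[t/4,4t]$. The union bound costs a factor $t^C$. Lemma~\ref{size} supplies the upper bound on $u$.

\begin{proof}[Proof of Lemma~\ref{Theta}]
Take $n=t^\ve$, so that the exceptional paths carry negligible mass. Let $g(s)=\Theta(s)-s/(10\sqrt m)$, and suppose $g(t_2)-g(t_1)\ge\delta m$ for a fixed $\delta>0$. We may assume $g\ge g(t_1)$ on $[t_1,t_2]$. By \eqref{osc}, clusters with $u(t_1)\ge200m$ stay above $100m$ and gain at least $\delta m/2$ in $u$. By \eqref{ap2}, their total $x$-mass increases by at least $\delta m\,t^{-2/3-o(1)}$.

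The total $x$-mass, monomers included, is conserved. The part in sizes $\ell\le t^{1/100}$ is constant up to $O(t^{-1/7})$ by Pinsker's inequality. By \eqref{ap2}, the remaining clusters with $u(t_1)<200m$ carry at most $m^{3/2}t^{-1+o(1)}$. So $\delta t^{-\ve}\le t^{-3\ve/2+o(1)}$, which is false. This proves the upper bound.

The upper bound and \eqref{osc} have the following consequence:
\begin{equation}\label{noreturn}
\text{while }m/100\le u\le40m,\text{ the value of $u$ cannot increase by more than }o(m).
\end{equation}
So clusters with $u(t_2)\ge m$ were above $m/2$ throughout $[t_1,t_2]$. If $\Theta(t_2)-\Theta(t_1)\le-\delta m$, each of them has lost at least $\delta m/2$. The same mass balance, with $t_1$ and $t_2$ exchanged, excludes this.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{regular}]
At each dyadic scale $t\ge t_0/4$ use the parameter $n+t^{2\ve}$. The first bound in \eqref{osc} and the pushes are $o(m(t))$, so \eqref{noreturn} holds. A cluster that is large at time $t$ is thus above $(1-o(1))m(t)$ on $[t/4,t]$. In particular it is large at $t/2$. Induction gives the lower bound in \eqref{range}. The bounds after $s'$ in Lemma~\ref{comp} then give the rest.
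\end{proof}

Statement \eqref{noreturn} also holds for characteristics. Hence $\Ga(t)\ge2m(t)$ implies $\Ga(s)\ge\frac32m(s)$ for all large $s\le t$.

\section{Response to a push and expansion of the flow}\label{s4}

\subsection{Strategy and results}
We couple two clusters with different pushes by the basic coupling. Each of the $2k$ types of jump is made jointly at the smaller of the two rates, and by one cluster alone at the excess rate. Since $\ell^{1/3}$ increases and $b_\ell/\ell$ decreases, the componentwise order is preserved when the upper cluster has the larger push.

Either cluster may be sampled first. We call it the \emph{leader}, with rates $r_j$, and call the other the \emph{follower}, with rates $\tilde r_j$. The follower omits a jump of the leader with probability $p_j=(1-\tilde r_j/r_j)_+$, and jumps alone at rate $(\tilde r_j-r_j)_+$. The next lemma remains useful when the leader is conditioned on a very rare event.

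\begin{lemma}\label{coupling}
Let $X(t)\le X'(t)$, with pushes $a\le a'$ at time $t$ of modulus at most $t^{2/3-\nu}$. Put $\Delta=u'-u$, and suppose $\Delta_0:=\Delta(t)+a'-a\ge t^\nu$. Outside events $B_1$ and $B_2$, and as long as both paths satisfy \eqref{range},
\[
\Delta(s)=\big(1+O(t^{-\nu/5})\big)\,\Delta_0\exp\int_t^s\mu(u,u'),\qquad t+t^{1-\nu}\le s\le2t .
\]
Here $B_1$ has probability at most $\exp(-t^{2/3-\nu})$. Given the whole path of the leader, $B_2$ has probability at most $\exp(-t^{\nu/3})$. If $a=a'$, the formula holds from $s=t$ on.
\end{lemma}

We use this first to show that the flow does not contract relative to the scale $t^{2/3}$.

\begin{proposition}\label{expand}
Let $\delta>0$ be small and $T$ large. If $1\le t\le T$ and $v\le t^{2/3}T^\delta$ is in the domain of $\Phi_{t,T}$, then $\Phi'_{t,T}(v)\ge(T/t)^{2/3}T^{-10\delta}$.
\end{proposition}

\begin{corollary}\label{shadow}
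Let $t_0$ be large, $n\le t_0^{2/3-3\nu}$, and let $u$ be $n$-regular on $[t_0,t_1]$. For $t_0\le s\le t\le t'\le t_1$,
\[
\big|\Phi_{s,t}^{-1}(u(t))-\Phi_{s,t'}^{-1}(u(t'))\big|\le\sqrt n\,s^{2/3}t^{-1/3+\nu/2}.
\]
In particular $u(s)$ is within $s^{2/3-\nu}$ of the characteristic through $u(t')$.
\end{corollary}
\begin{proof}
Let $\Ga$ be that characteristic. Then
\[
u(s)-\Ga(s)=-\int_s^{t'}\exp\Big(-\int_s^\tau\mu(u,\Ga)\Big)\,d\cE(\tau).
\]
Go backwards from $t'$ while $|u-\Ga|(s)\le s^{2/3-\nu}$. There $\mu(u,\Ga)=\mu(\Ga,\Ga)+O(s^{-1-\nu/2})$. The weight in the integral is monotone in $\tau$, and by Proposition~\ref{expand} it is at most $C(s/\tau)^{2/3}\tau^{20\ve}$. Summing over dyadic intervals gives $|u-\Ga|(s)\le\sqrt n\,s^{1/3+C\ve}$. So the restriction is never reached. Apply this bound at time $t$, and Proposition~\ref{expand} to $\Phi_{s,t}$.
\end{proof}

We also need the cost of a push. Let $N$ be the number of attachments during it, and $\bar N$ their compensator. The pushed measure $\bP'$ has density
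\begin{equation}\label{density}
\exp\big(\la(N-\bar N)-(e^\la-1-\la)\bar N\big),\qquad\la^2\bar N\le Ca^2t^{-2/3+\nu+\ve}\ \text{ on regular paths.}
\end{equation}
Suppose that all pushes in Proposition~\ref{regular} satisfy $|a|\le\sqrt n\,t^{1/3-\nu}$. For fixed $\alpha\in(0,1)$ and a set $B$ of regular paths born before time $T$, H\"older's inequality gives
\begin{equation}\label{Holder}
\bP'(B)\le e^{o(n)}(CT)^\alpha\,\bP(B)^{1-\alpha}.
\end{equation}

\subsection{Proof of Lemma~\ref{coupling}}
Let $Z=X'-X\ge0$, so that $|Z|=t^{1/3+O(\ve)}\Delta$. During the push we put $\hat\Delta=\Delta_0$ and stop if $\Delta>2\Delta_0$. Afterwards we put $\hat\Delta=\Delta$ and stop if $\Delta<\Delta_0/2$. We also stop if the leader makes more than $t^{4/3+\ve}$ jumps, and include this event in $B_1$. By \eqref{range} all rates are $t^{1/3+O(\ve)}$. Single jumps occur at rate at most $t^{-1/3+C\ve}\hat\Delta$, and $p_j\le t^{-2/3+C\ve}\hat\Delta$.

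\emph{Martingales.} We use the function $\Delta/\Delta_0$ during the push, and the functions $\log\Delta$ and $G=\cV(Z)/x(Z)^2$ afterwards. Each changes by at most $t^{-1+C\ve}$ at a joint jump, and by at most $t^{-1/3+C\ve}/\hat\Delta$ at a single jump. Their second order Taylor terms contribute at most $t^{-\nu+C\ve}$ to the integrated drift.

Let $N_j$ count the leader's jumps of type $j$, and let $N_j^\circ$ count those that the follower omits. Write
\[
dN_j^\circ-p_jr_j\,ds=p_j(dN_j-r_j\,ds)+(dN_j^\circ-p_j\,dN_j).
\]
Accordingly, split the martingale part of each function as $\cM_1+\cM_2$.
\begin{itemize}
\item $\cM_1$ contains the joint jumps and the first term above. Its jumps are at most $t^{-1+C\ve}$, and $\langle\cM_1\rangle\le t^{-2/3+C\ve}$.
\item $\cM_2$ contains the second term and the follower's single jumps. It is a martingale given the leader's path, with jumps at most $t^{-1/3}$ and conditional quadratic variation at most $t^{-\nu+C\ve}$.
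\end{itemize}
By \eqref{Fr}, both stay below $t^{-\nu/4}$ in modulus outside events $B_1$ and $B_2$ as stated.

\emph{During the push.} By \eqref{Lx} the drift of $\Delta$ is
\[
(a'-a)t^{\nu-1}\big(1+O(t^{-1/7})\big)+t^{C\ve}\,O\big(|\theta|t^{-2/3}+t^{-1}\big)\Delta .
\]
By \eqref{ap1} the last coefficient has integral $O(t^{-\nu/3})$. So $\Delta=(1+O(t^{-\nu/4}))\Delta_0$ at the end of the push, while $\int\mu=O(t^{-\nu/2})$ over it.

\emph{After the push.} On the segment from $X$ to $X'$, the Jacobian of the drift is
\[
d_i\ell^{-2/3}\big(\omega_i-\delta_{ij}+O(t^{-1/7})\big).
\]
So $Z$ has drift $t^{-2/3+O(\ve)}(B(Z)+O(t^{-1/7}|Z|))$. Since $G$ is bounded, \eqref{Lyap} gives $\int G\,ds\le t^{6/7+C\ve}$. Next,
\[
\frac{\ell'}{x'}-\frac\ell x=\frac{x(Z)}{x'}\Big(\frac{|Z|}{x(Z)}-\frac\ell x\Big)=O\big(t^{-2/3+C\ve}\Delta\,(\sqrt G+|\chi|)\big).
\]
By \eqref{Lx}, the drift of $\log\Delta$ is therefore $\mu(u,u')+O(t^{-2/3+C\ve}|\theta|(\sqrt G+|\chi|))$. By \eqref{ap1} the error has integral at most $t^{-1/14+C\ve}$. This proves the formula, and shows that the stopping rules for $\Delta$ are never used. \qed

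\subsection{Proof of Proposition~\ref{expand}}
The idea is that a contracting region would trap slightly pushed clusters, so that too many would survive. Take $\nu=\delta^2$, $\ve=\nu^2$ and $n=1$. Put $t_j=2^jT^\nu$ and $E_j=T^{2\nu}t_j^{1/3}$.

\emph{Barriers.} Let $U_\alpha$ start from $0$ just before $t_0$, jump by $\alpha E_j$ at each $t_j$, and solve \eqref{char} in between. For a regular path $u$, let $U_\alpha[u]$ be the solution with the initial value and the defect of $u$, and these additional jumps. A jump $E_j$ exceeds the oscillation of the defect on $[t_j,t_{j+1}]$, and $E_0$ also covers $u(t_0)$. Since $\mu>0$, comparison gives
\[
u\le U_1,\qquad U_4\le U_5[u]\le U_6[u]\le U_7 .
\]
By \eqref{ap2} and Proposition~\ref{regular}, $2m(t)\le U_1\le U_7\le T^{3\nu}t^{2/3}$ on $[T^\delta,T]$. The gap $G=U_7-U_4$ is non-decreasing, and $U_4-U_1\ge G$ by concavity. We claim that
\begin{equation}\label{gap}
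G(t)\ge T^{-\delta}t^{2/3}\qquad\text{for }T^{2\delta}\le t\le T .
\end{equation}

\emph{Proof of the claim.} Suppose it fails at $t^*$. Let $t_*$ be the last $t_j$ below $t^*T^{-\delta/2}$. Then $G(t)\le T^{-\delta/2}t^{2/3}$ on $[t_*,t^*]$. Let the leader $X$ be unpushed and large at $t_*$. Let $X'\ge X$ receive pushes $a_j=t_j^{1/3-\nu}$ at all $t_j<t_*$. Proposition~\ref{regular} and Lemma~\ref{coupling} apply on a set of pairs of measure at least $t_*^{-1-o(1)}$.

On this set let $a,b,c$ be the gaps between $u$, $u'$, $U_5[u']$ and $U_6[u']$. On $[t_j,t_{j+1})$ replace $a$ by $(a(t_j)+a_j)\exp\int\mu(u,u')$. The set
\[
\{(a,b,c):(1+b/a)(1+b/c)\le K\}
\]
is a convex cone, because $\log(1+1/\alpha)$ is convex. For $K\ge T^{4\nu}$ it contains the jumps $(a_j,5E_j,E_j)$. Between jumps, \eqref{cross} and Lemma~\ref{coupling} show that $K$ has to be increased by a factor of at most $1+O(t_j^{-\nu/6})$. Hence $b\le2T^{4\nu}c$ at time $t_*$.

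After $t_*$, while $X'$ is large and $b\le4T^{4\nu}c$, we use $c\le G$ to get
\[
\frac d{dt}\log\frac bc\le t^{-5/3+C\ve}(b+c)\le t^{-1}T^{-\delta/3}.
\]
The jumps do not raise $\max(b/c,5)$. So $b\le4T^{4\nu}c$ persists, and $u'\ge U_4-4T^{4\nu}G\ge\frac32m(t)$. Thus $X'$ stays large until $t^*$. By \eqref{Holder} and \eqref{ap2}, this event has measure at most $(t^*)^{-1}T^{o(1)}$. Since $t^*/t_*\ge T^{\delta/2}$, we have a contradiction, and \eqref{gap} follows.

\emph{Conclusion.} Let $t\ge T^{4\delta}$. By \eqref{gap} the jumps after $t$ change $\log G$ by $o(1)$ in total. So
\[
\exp\int_t^T\mu(U_4,U_7)\ge(T/t)^{2/3}T^{-2\delta}.
\]
Let $\tilde\Phi$ be the solution map from $t$ to $T$ with the forcing of $U_1$. It is defined on $[U_1(t),\infty)$. Its trajectory from $U_4(t)$ stays below $U_4$, so $\tilde\Phi'(U_4(t))$ obeys the same lower bound. By \eqref{Koebe} and \eqref{gap}, $\tilde\Phi'(2t^{2/3}T^\delta)\ge(T/t)^{2/3}T^{-7\delta}$. A characteristic that starts lower stays lower, and so expands at least as much.

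For $t<T^{4\delta}$, use $\Phi'\ge1$ until time $T^{4\delta}$ and then the case just proved. \qed

\section{Regularity of the tail}\label{s5}

\subsection{Strategy and results}
Let $N(v,t)=\bP(u(t)>v)$. The main result of this section says that each far part of the tail is an exponential distribution transported by the flow.

\begin{proposition}\label{tail}
There is $\ve>0$ with the following property. For each large $\xi$ there are characteristics $\Ga_r^\xi$ whose values at some time before $\xi^{15}$ form an increasing affine function of $r$. As $\xi\to\infty$, uniformly for bounded $r$ and $t\ge\xi^{15}$,
\[
N\big(\max\{\Ga_r^\xi(t),2m(t)\},t\big)\le(1+o(1))\,e^{-\xi-r},
\]
with asymptotic equality whenever $\Ga_r^\xi(t)\ge2m(t)$.
\end{proposition}

Throughout the section $T=\xi^{3/2}$. We start from a large deviation estimate.

\begin{lemma}\label{LD}
Let $\kappa>0$ be small and $\gamma=\kappa/11$. For large $\xi$ there is a positive, concave, non-decreasing function $U$ on $[0,10\xi]$ such that at time $T^{1+\kappa}$
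\[
\bP\big(u>U(\eta)\big)\le\exp(-\eta+\xi T^{-\gamma}),\qquad\bP\big(u\ge U(\eta)\big)\ge\exp(-\eta-\xi T^{-\gamma}).
\]
\end{lemma}

\subsection{Large deviations and proof of Lemma~\ref{LD}}
Let $J=\lceil T^{3\kappa}\rceil$, $\tau=T^{1+\kappa}/J$ and $I=\lfloor T^\kappa\rfloor$. Block $j$ is the interval $[j\tau,(j+1)\tau]$, for $1\le j<J$. Let $\bar\Theta(t)=\max_{[\tau,t]}\Theta$. By Lemma~\ref{Theta}, $0\le\bar\Theta-\Theta\le T^{2/3-c_0}$ for some $c_0\in(0,1/6)$ independent of $\kappa$. We take $\kappa$ small compared with $c_0$ and $p-2/3$. Put
\[
y=(u+\bar\Theta-\Theta)^{5/4},\qquad b(t,y)=\tfrac54\bar\Theta'(t)\,y^{1/5}-\tfrac56y^{-1/5}.
\]
The function $b$ is increasing and concave in $y$. We use the scales
\[
y_\pm=T^{5/6\pm2\kappa},\qquad\delta=T^{5/6-c_0/2},\qquad\delta_1=T^{5/6-3\kappa/5},
\]
and the cost $S(g)=g^2/(2\sigma^2\tau)$, where $\sigma^2=\frac{25}{18}\bar d$.

\emph{One block.} Start a cluster at a time $s$ in a block. Stop it at the end of the block or when $y$ leaves $[y_-,y_+]$. Let $w(t)=y(t)-y(s)-\int_s^tb$. By \eqref{Lx} and the first bound in \eqref{chi}, applied with a multiple of $\kappa$, the following holds outside an event of probability $\exp(-T^{2/3+\kappa})$:
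\[
w=\cM+o(\delta),\qquad\langle\cM\rangle_t=\sigma^2(t-s)+O(\tau T^{-c_0+C\kappa}).
\]
Here $\cM$ is a martingale with jumps at most $T^{-1/6+C\kappa}$. By \eqref{Fr}, $\sup|w|\le\delta$ outside probability $\exp(-T^{1/4})$. For $g\ge0$ with $S(g)\le20\xi$, \eqref{Fr} also gives
\begin{equation}\label{up}
P(\sup w\ge g+\delta)\le\exp\big(-S(g)+\xi T^{-c_0/3}\big).
\end{equation}
If $s$ is the beginning of the block, then
\begin{equation}\label{low}
P\big(w(t)\ge g(t-s)/\tau-\delta\text{ until stopping}\big)\ge\exp\big(-S(g)-\xi T^{-c_0/3}\big).
\end{equation}
To see \eqref{low}, multiply the rate of each jump by $\exp(\la\,\Delta y)$, where $\Delta y$ is the change of $y$ and $\la=g/(\sigma^2\tau)$. These factors are $1+O(T^{-1/3+C\kappa})$, so \eqref{chi} still holds. With tilted probability at least $1/2$ we have $\sup|\cM-\la\langle\cM\rangle|\le\delta/2$. There the event in \eqref{low} occurs, and the logarithm of the likelihood ratio is at most $S(g)+\la\delta+\xi T^{-c_0/2}$.

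\emph{A concave model.} For $g=(g_1,\dots,g_{J-1})\ge0$, let $Y^g$ start just before time $I\tau$ from $3\delta_1+\sum_{j<I}g_j$. Let it jump by $g_j+2\delta$ at time $j\tau$ for $I\le j<J$, and solve $Y'=b(t,Y)$ in between.

By Proposition~\ref{regular} some regular cluster has $y\ge2y_-$ throughout and $\sup|w|\le\delta$ on every block. Comparison with it gives $Y^0\ge2y_-$. Since $b$ is increasing, $Y^g\ge2y_-+g_j$ on block $j\ge I$. Since $b$ is concave, $Y^g$ is concave in $g$. Hence
\[
Y(\eta)=\max\Big\{Y^g(J\tau):\sum_jS(g_j)\le\eta\Big\}
\]
is concave and non-decreasing, and so is $U=Y^{4/5}-(\bar\Theta-\Theta)(J\tau)$.

By Lemma~\ref{size}, outside measure $e^{-15\xi}$ we have $y\le y_+$ throughout, $y(\tau)\le C\sqrt{\xi\tau}=o(\delta_1)$, and $y\le T^{5/6}$ until time $I\tau$. While $y\ge y_-$, the positive part of the drift then adds at most $\delta_1$ before $I\tau$. The negative part has rate at most $\delta_1/(I\tau)$.

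\emph{Upper bound.} For a path, let $g_j$ be the positive part of $\sup w-\delta$. Here the supremum is also taken over the starting time $s$, which may be $j\tau$ or any jump time in block $j$. The preceding bounds give $y(I\tau)\le3\delta_1+\sum_{j<I}g_j$.

On each later block, comparison gives $y\le Y^g$. If the path has been below $y_-$ in the block, we start the comparison at a jump time of its last upcrossing with $y\le\frac32y_-$.

By \eqref{up}, the conditional probability of $g_j\ge g$ given the past is at most $T^C\exp(-S(g)+\xi T^{-c_0/3})$. We discard the paths with some $S(g_j)>20\xi$, round the $g_j$ down to integers, and sum over the at most $T^J$ possibilities. This bounds the measure of $\sum S(g_j)>\eta$ as required.

\emph{Lower bound.} Let $g$ attain $Y(\eta)$, put $g_J=0$, and set
\[
\tilde g_j=g_{j+1}+4\delta+6\delta_1I^{-1}1_{j<I}.
\]
By Cauchy-Schwarz, $\sum S(\tilde g_j)\le\eta+C\xi T^{-\kappa/10}$. Start from the clusters with $y(\tau)\ge2y_-$, which have measure at least $T^{-2}$. Require the event \eqref{low} with $\tilde g_j$ on each block $j$.

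Such a path stays above $y_-$ until $I\tau$. Since $g_1=o(\delta_1)$, it has $y(j\tau)\ge Y^g(j\tau+)+\delta$ for $j=I$. Whenever this inequality holds, comparison gives $y\ge Y^g+\tilde g_j(t-j\tau)/\tau$ on block $j$, so it holds for $j+1$ as well. Thus $y(J\tau)\ge Y(\eta)$, unless the path exceeds $y_+$, which has negligible measure. \qed

\subsection{Proof of Proposition~\ref{tail}}
Fix $\kappa$ and $\gamma$ as in Lemma~\ref{LD}, and let
\[
\beta=\gamma/10,\qquad\beta_0=\beta/100,\qquad\nu=\beta_0/100,\qquad\ve=\nu^2,\qquad n=20\xi,
\]
\[
t_0=T^{1+\beta_0},\qquad t_1=T^{1+\beta},\qquad t_2=T^{1+\kappa},\qquad t_3=T^{10}=\xi^{15}.
\]
We ignore the exceptional sets of Proposition~\ref{regular} and the events $B_1$. Together they have measure $O(e^{-20\xi})$. For $t\ge t_1$ define
\[
\phi_t(v)=t^{-2/3}\Phi_{t_1,t}(t_1^{2/3}v),\qquad A_t=\phi_t^{-1}\big(t^{-2/3}u(t)\big).
\]
So $A_t$ is the position of the cluster, pulled back to time $t_1$. On regular paths $A_t\le2t_1^\ve$, and Corollary~\ref{shadow} gives
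\begin{equation}\label{At}
|A_t-A_{t'}|\le CT^{1/3}t^{-1/3+\nu}\le T^{-\beta/4},\qquad t_1\le t\le t'.
\end{equation}
Let $A=A_{t_3}$ for clusters that are large at $t_3$, and $A=-\infty$ for the others. Put
\[
P(v)=\bP(A\ge v),\qquad Q(\eta)=\sup\{v:P(v)\ge e^{-\eta}\},\qquad v_0=Q(\xi).
\]

\emph{Step 1: a push is a translation.} Couple $X\le X'$ with pushes at time $s\in\{t_0,t_1\}$, of modulus at most $\sqrt n\,s^{1/3}$, which differ by $a\ge T^{11\nu}$. Suppose that both clusters are large at $t_3$. Apply Lemma~\ref{coupling} on successive dyadic intervals. By Corollary~\ref{shadow}, replacing $u,u'$ by the characteristics through their endpoints changes $\int\mu$ by $o(1)$. Hence, outside an event of conditional probability $o(1)$ given the leader,
\begin{equation}\label{transl}
\Phi_{s,t_3}^{-1}(u'(t_3))-\Phi_{s,t_3}^{-1}(u(t_3))=(1+o(1))\,a .
\end{equation}

\emph{Step 2: the quantiles are spread out.} Take an unpushed leader, and push the follower by $\sqrt\xi\,t_0^{1/3-\nu}$ at $t_0$. By \eqref{transl} and Proposition~\ref{expand}, $A'-A\ge T^{-\beta_0}$. Then \eqref{Holder} with $\alpha=1/4$ gives
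\begin{equation}\label{spread}
Q(2\eta)-Q(\eta)\ge T^{-\beta_0},\qquad\xi/8\le\eta\le5\xi .
\end{equation}

The clusters with $u(t_3)\ge t_3^{2/3-\ve/2}$ have measure at least $t_3^{-2}$. So one of them has $A\le Q(\xi/8)$ and is regular with $\ve/2$ in place of $\ve$. By Corollary~\ref{shadow}, $\phi_t(Q(\xi/8))\ge2t^{-\ve}$ on $[t_1,t_3]$. Together with \eqref{At} and \eqref{spread} this shows:
\begin{equation}\label{survive}
\text{a cluster with }A_t\ge Q(\xi/4)\text{ at some }t\in[t_1,t_3]\text{ stays large until }t_3 .
\end{equation}
This also holds for pushed clusters.

Write $\phi=\phi_{t_2}$. By Proposition~\ref{expand}, concavity and \eqref{Koebe}, for $v,v'\in[Q(\xi/4),3t_1^\ve]$ with $|v-v'|\le T^{-\beta}$,
\begin{equation}\label{dist}
\phi(v)\le T^\nu,\qquad T^{-\nu}\le\phi'(v)\le T^{2\beta_0},\qquad\phi'(v')=(1+o(1))\phi'(v).
\end{equation}

\emph{Step 3: a supporting line.} Let $\hat U=t_2^{-2/3}U$. Lemma~\ref{size} gives $\hat U\le T^\nu$, so by concavity $\hat U$ has slope at most $T^\nu/\eta$ at $\eta$. By \eqref{At}, $|A-A_{t_2}|\le T^{-\kappa/4}$. Lemma~\ref{LD} and \eqref{survive} therefore give, for $\xi/2\le\eta\le5\xi$,
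\[
\phi\big(Q(\eta)-T^{-\kappa/4}\big)\le\hat U(\eta+2\xi T^{-\gamma}),\qquad\hat U(\eta-2\xi T^{-\gamma})\le\phi\big(Q(\eta)+T^{-\kappa/4}\big).
\]
Thus $|\phi\circ Q-\hat U|\le CT^{\nu-\gamma}$ there.

Choose $h$ so that $h\phi'(v_0)$ is a supergradient of $\hat U$ at $\xi$. By \eqref{spread} and \eqref{dist},
\[
T^{-2\beta_0}\le\xi h\phi'(v_0)\le T^\nu,\qquad T^{-4\beta_0}\le\xi h\le T^{2\nu}.
\]
Let $R=\xi T^{-\gamma/2}$. The error $T^{\nu-\gamma}$ is $o(h\phi'(v_0)R)$. So \eqref{dist} gives $Q(\xi+r)\le v_0+hr+o(hR)$ for $|r|\le3R$. It follows that
\begin{equation}\label{support}
\log P(v_0+hr)\le-\xi-r+o(R),\qquad|r|\le2R .
\end{equation}

\emph{Step 4: convexity removes the error.} Let $P_r$ be the measure of $\{A\ge v_0\}$ after a push of size $hrt_1^{2/3}$ at $t_1$. Let $r\ne0$ be fixed, or let $r=\pm R$. The modulus of the push then lies between $T^{11\nu}$ and $\sqrt n\,t_1^{1/3}$.

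Couple the pushed and the unpushed cluster. They agree at $t_1$. If the leader has $A\ge v_0-2hR$, then by \eqref{At} and \eqref{survive} the follower is also large at $t_3$. Using \eqref{transl} with each of the two as leader, we get
\begin{equation}\label{twosided}
(1-o(1))\,P\big(v_0-hr+o(h|r|)\big)\le P_r\le(1+o(1))\,P\big(v_0-hr-o(h|r|)\big).
\end{equation}

In \eqref{density} the parameter $\la$ is linear in $r$. So the function
\[
g(r)=\log\bE\big[e^{\la(N-\bar N)};\ A\ge v_0,\ \text{the path is regular}\big]
\]
is convex. By \eqref{density} it differs from $\log P_r$ by $O(r^2T^{2\beta}/\xi)+o(1)$, which is $o(1+|r|)$ for $|r|\le R$. Also $g(0)\ge-\xi-o(1)$. Now \eqref{support} and \eqref{twosided} give
\[
g(R)-g(0)\le R+o(R),\qquad g(0)-g(-R)\ge R-o(R).
\]
By convexity every difference quotient $(g(r)-g(0))/r$ with $|r|\le R$ is $1+o(1)$. Thus $P_r=(e^r+o(1))P(v_0)$ for fixed $r$. From \eqref{twosided}, the monotonicity of $P$ and the definition of $v_0$, we conclude that
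\begin{equation}\label{expo}
P(v_0+hr)=(1+o(1))\,e^{-\xi-r}\qquad\text{locally uniformly in }r .
\end{equation}

\emph{Step 5: later times.} Put $\Ga_r^\xi(t)=t^{2/3}\phi_t(v_0+hr)$. For a cluster that is large at $t\ge t_3$, \eqref{At} gives $|A_t-A_{t_3}|\le T^{-2}=o(h)$. If $u(t)>\Ga_r^\xi(t)$, then $A\ge v_0+hr-o(h)$, and \eqref{expo} gives the upper bound.

Conversely, let $\Ga_r^\xi(t)\ge2m(t)$, so that $\Ga_r^\xi\ge\frac32m$ on $[t_3,t]$. A cluster with $A\ge v_0+hr+2T^{-2}$ stays above $\Ga^\xi_r$ as long as it is large. Hence it does so until time $t$. This gives the lower bound. \qed

\section{Convergence to the self-similar profile}\label{s6}

\subsection{Strategy and results}
Let $\ve$ be as in Proposition~\ref{tail}, and put
\[
\sigma(t)=-\log N(2m(t),t)=(1+o(1))\log t .
\]
Define $Q(\xi,t)=\sup\{v:N(v,t)>e^{-\xi}\}$ for $\xi>\sigma(t)$, and $Q(\xi,t)=0$ otherwise. The scaling limits of $Q^{3/2}$ belong to the following class.

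\begin{definition}
An \emph{admissible LSW solution} is a continuous function $x(r,s)\ge0$ on $\mathbb R\times(0,\infty)$ with the following properties, where $u=x^{2/3}$.
\begin{enumerate}
\item[(a)] $x>0$ exactly for $r>r_0(s)$, where $r_0$ is continuous and non-decreasing, and $r_0(s)=\log s+O(1)$.
\item[(b)] Where $x>0$ we have $\partial_sx=\vartheta x^{1/3}-1$, with $1/\vartheta(s)=\int_{r_0}^\infty x^{1/3}e^{r_0-r}dr$.
\item[(c)] For $r>r_0(s)$ we have $u_r>0$, and $u_r^{-1/2}$ is concave in $r$. At $r=r_0(s)+2$ both $u$ and $u_r$ are comparable to $s^{2/3}$, uniformly in $s$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{compact}
Every sequence of times $t\to\infty$ has a subsequence along which, for all $s>0$,
\[
t^{-1}Q(\log t+r,ts)^{3/2}\to x(r,s)\ \text{ in }L^1(e^{-r}dr),\qquad\frac{\Theta(ts)-\Theta(t)}{t^{2/3}}\to\frac23\int_1^s\vartheta .
\]
Here $x$ is an admissible LSW solution with $\int xe^{-r}dr=M$.
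\end{proposition}

\begin{proposition}\label{Liouville}
Every admissible LSW solution satisfies $\vartheta(s)=\frac32(s/2)^{-1/3}$ and $e^{r_0(s)-r}=W(2x(r,s)/s)$ for $r>r_0(s)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\bar dq=1$, we have $\Lambda(t)=t/2$. Clusters that are not large do not contribute, because $\varphi(0)=0$. By Proposition~\ref{regular}, the large ones have $X/x\to\omega$, apart from a set of negligible mass. Their values of $x$ are distributed as $Q(\xi,t)^{3/2}$ under $e^{-\xi}d\xi$.

By the two propositions, all subsequential limits are the same, with $e^{-r_0(1)}\cdot\frac12\int_0^1W=M$. This gives the first statement. The second follows from \eqref{ap1} and by summing the limits of $\Theta(2t)-\Theta(t)$ over dyadic scales.
\end{proof}

\subsection{Compactness and proof of Proposition~\ref{compact}}
\emph{Sizes.} Let $\sigma(t)-O(1)\le\xi\le3\log t$, and let $r$ be bounded. If $\xi+r$ exceeds $\sigma(t)$ by a fixed amount, Proposition~\ref{tail} gives
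\begin{equation}\label{chart}
Q(\xi+r,t)=\Ga^\xi_{r+o(1)}(t).
\end{equation}
Where it is positive, $r\mapsto\Ga_r^\xi(t)$ is concave and satisfies \eqref{Koebe}. So successive unit increments of $Q(\cdot,t)$ grow by a factor of at most $1+o(1)$. Hence $Q(\sigma+j,t)\le C(1.1)^jQ(\sigma+\frac12,t)$ for $\sigma+j\le3\log t$.

By \eqref{ap2} and Proposition~\ref{regular}, $\int Q^{3/2}e^{-\xi}d\xi\to M$. By Lemma~\ref{size}, the range $\xi>3\log t$ contributes $o(1)$. Therefore
\begin{equation}\label{Qsize}
ce^{2\sigma/3}\le Q(\sigma+j,t)\le C(1.1)^je^{2\sigma/3},\qquad\tfrac12\le j\le3\log t-\sigma .
\end{equation}
Since $m(t)=o(e^{2\sigma/3})$, concavity shows that $\Ga_r^\xi(t)$ is positive exactly for $r>\sigma(t)-\xi+o(1)$. It also shows that $N(4m,t)\sim N(2m,t)$. So, up to $o(1)$, the function $\sigma$ is non-decreasing and continuous.

\emph{No concentration at one size.} Let $\tau_j$ be the first time with $\sigma\ge j$. Put
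\[
D_j=e^{-j}(\tau_{j+1}-\tau_j),\qquad g_j=e^{-2j/3}\big(Q(j+3,\tau_j)-Q(j+2,\tau_j)\big)\in(0,C].
\]
Write $\Ga_r=\Ga_r^j$. By \eqref{Koebe}, at time $\tau_j$ both $\Ga_2-\Ga_{1/2}$ and $\Ga_4-\Ga_3$ are comparable to $g_je^{2j/3}$. On $[\tau_j,\tau_{j+1}]$ the values $\Ga_2,\Ga_3,\Ga_4$ are comparable to $e^{2j/3}$. So the second gap grows at a rate at least $ce^{-j}$.

The first gap grows at a rate at most $Ce^{-j}$ until it reaches $\Ga_2/2$. It must reach this value, because $\Ga_{1/2}$ is extinct at $\tau_{j+1}$. Hence
\[
g_{j+1}\ge cg_je^{cD_j},\qquad g_je^{CD_j}\ge c .
\]
It follows that $g_{j+1}\ge cg_j^{1-c'}$ for some $c'\in(0,1)$. So $g_j\ge c$, and then $D_j\le C$.

By Lemma~\ref{Theta}, $\Theta$ can drop by at most $o(e^{2j/3})$ on $[\tau_j,\tau_{j+1}]$. The extinction of $\Ga_{1/2}$ therefore takes a time at least $ce^j$, that is $D_j\ge c$. We conclude that $\sigma(t)=\log t+O(1)$.

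\emph{The limit.} There are now at most $C/t$ clusters with $u>2m(t)$, and \eqref{Qsize} controls their sizes. Repeat the proof of the upper bound in Lemma~\ref{Theta} with $m=\alpha t^{2/3}$, for a small constant $\alpha$. Locally in $s$, the rescaled function $\tilde\Theta(s)=t^{-2/3}(\Theta(ts)-\Theta(t))$ then satisfies
\begin{equation}\label{equi}
-o(1)\le\tilde\Theta(s_2)-\tilde\Theta(s_1)\le\frac{s_2-s_1}{10\sqrt\alpha}+C\alpha^{3/2}+o(1).
\end{equation}
Along a subsequence it converges locally uniformly to a continuous non-decreasing function $\Theta_\infty$.

Consider $t^{-2/3}\Ga_r^{\log t}(ts)$. By \eqref{Koebe} and the bounds above, we may assume that it converges in $C^1_{\rm loc}(r>\log s+C)$ for a sequence of values $s\downarrow0$. At later times it converges to the solution of \eqref{char} with forcing $\Theta_\infty$. Once that solution reaches $0$, the limit stays $0$ by \eqref{equi}.

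Call the limit $u$, and put $x=u^{3/2}$. By \eqref{chart} and \eqref{Qsize} we get the stated $L^1$ convergence, and $\int xe^{-r}dr=M$. Integrating $dx=\frac32x^{1/3}d\Theta_\infty-ds$ against $e^{-r}dr$ gives $\Theta_\infty'=\frac23\vartheta$ with $\vartheta$ as in (b). Properties (a) and (c) pass to the limit. The function $r_0$ is continuous because distinct characteristics die at distinct times. \qed

\subsection{A maximum principle and proof of Proposition~\ref{Liouville}}
Write $\la=r-r_0(s)$. For fixed $r$ we have $\la\to\infty$ as $s\to0$.

\emph{Step 1: the support is bounded.} A positive concave function on a half line is non-decreasing. So by (c), $u$ is concave in $r$, and
\[
0\le n:=-u_{rr}/u_r\le2/\la,\qquad u\le Cs^{2/3}(1+\la).
\]
In particular $u(r,s)\to0$ as $s\to0$. Since $\vartheta\le Cs^{-1/3}$ by (b) and (c), we get $u\le\frac23\int_0^s\vartheta\le Cs^{2/3}$. So $u\asymp s^{2/3}$ for $\la\ge2$.

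We have $\partial_s\log u_r=\frac13u^{-3/2}$, and $n\to0$ as $s\to0$. Hence
\begin{equation}\label{n}
n=\frac12\int_0^su^{-5/2}u_r\,ds',\qquad-n_r=\frac{n^2}2+\frac54\int_0^su^{-7/2}u_r^2\,ds'.
\end{equation}
Let $\Pi(\la)$ be the supremum of $u_r/u$ over all $(r,s)$ with $r-r_0(s)\ge\la$. By \eqref{n} and (c), $n\ge c$ at $\la=2$, and
\begin{equation}\label{Riccati}
\partial_r(1/n)=\tfrac12+O(\Pi(\la))/n .
\end{equation}

\emph{Step 2: the edge of the support.} Fix $s$. Let $r_1,r_2,r_3$ correspond to the values $2,\la,2\la$ of $r-r_0(s)$, and let $u_i=u(r_i,\cdot)$. By \eqref{n},
\[
\log\frac{u_r(r_i,s)}{u_r(r_{i+1},s)}\asymp\int_0^s(u_{i+1}-u_i)\,s'^{-5/3}ds'.
\]
The left side is at least $\log(c\la)$ for $i=1$, and at most $\log4$ for $i=2$. The ratio $(u_2-u_1)/(u_3-u_2)$ increases with time, because $\mu$ is decreasing. So at time $s$ it is at least $c\log(c\la)$. This gives $u_3-u_2\le Cs^{2/3}/\log\la$, and by concavity $\Pi(\la)\le C/(\la\log\la)$.

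Now \eqref{Riccati} gives $1/n\le(\frac12+o(1))\la$, and so $\Pi(\la)\le C\la^{-3/2}$. A second use of \eqref{Riccati} gives $n=2/\la+O(\la^{-3/2})$. Let $\bar x(s)=\sup_rx(r,s)\asymp s$ and $y=1-x/\bar x$. Integrating $n$, we find a function $B(s)$ with $c\le B\le C$ such that, uniformly in $s$,
\begin{equation}\label{pole}
x_r=B\bar x\,\la^{-2}\big(1+O(\la^{-1/2})\big),\qquad y=B\la^{-1}\big(1+O(\la^{-1/2})\big).
\end{equation}

Put $\kappa(s)=\vartheta\bar x^{1/3}$. Letting $r\to\infty$ in the equations for $x$ and $x_r$ gives $\bar x'=\kappa-1$ and $(\log B\bar x)'=\kappa/(3\bar x)$. Write $w=x/\bar x$, and regard $\la$ as a function of $w$. Together with (b) we obtain
\begin{equation}\label{B}
\frac{B'}B=\frac{1-\frac23\kappa}{\bar x},\qquad\frac1\kappa=\int_0^1e^{-\la(w,s)}\,d(w^{1/3}).
\end{equation}

\emph{Step 3: the profile is controlled by the past of $B$.} Let $Y=B/y$. By \eqref{pole}, $Y\to\infty$ and $Y_r\to1$ as $s\to0$ with $r$ fixed. A computation gives
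\[
\partial_sY=-\frac{\kappa B}{\bar x}\,H\Big(\frac BY\Big),\qquad H(y)=\frac{1-\frac y3-(1-y)^{1/3}}{y^2}=\frac19+\frac{5y}{81}+\cdots.
\]
All Taylor coefficients of $H$ are positive, so $\psi(y)=yH'(y)/H(y)$ is increasing. Differentiating in $r$ gives $\partial_s\log Y_r=-\psi(B/Y)\,\partial_s\log Y$. We parametrize the past of a characteristic by $Y'=Y(r,s')$ and get
\[
\log Y_r(r,s)=\int_{Y(r,s)}^\infty\psi\Big(\frac{B(s')}{Y'}\Big)\frac{dY'}{Y'} .
\]
Let $B_-=\inf B$ and $B_+=\sup B$. Since $\psi$ is increasing,
\begin{equation}\label{sandwich}
Y_r\ge9H(B_-/Y),\qquad\text{and}\qquad Y_r\le9H(B_+/Y)\ \text{ if }Y>B_+ .
\end{equation}
Moreover $\la(w,s)=\int_B^{B/(1-w)}dY/Y_r$. For any constant $b>0$,
\[
\int_b^{b/(1-w)}\frac{dY}{9H(b/Y)}=-\frac b3\log W(w).
\]

\emph{Step 4: conclusion.} The function $I(b)=\int_0^1W^{b/3}d(w^{1/3})$ is strictly decreasing. Integrating the identity $(2-3w^{1/3}+w)W'=-W$ by parts gives $I(3)=2/3$.

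As a function of $\log s\in\mathbb R$, $B$ is bounded and continuously differentiable. So there are times $s_j$ with $B(s_j)\to B_+$ and $s_jB'(s_j)\to0$. By \eqref{B}, $\kappa(s_j)\to3/2$. By \eqref{sandwich}, $\limsup e^{-\la(w,s_j)}\le W(w)^{B_+/3}$. The second identity in \eqref{B} then gives $2/3\le I(B_+)$, that is $B_+\le3$. The same argument at the infimum gives $B_-\ge3$.

Hence $B\equiv3$, $\kappa\equiv3/2$ and $\bar x=s/2$. Finally \eqref{sandwich} gives $e^{-\la}=W(w)$. \qed

\end{document}
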